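# Hardness of approximating the covering radius of a lattice: the threshold 2 and the Euclidean norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the covering radius of a lattice is $\Pi_2$-hard to approximate within $2-\varepsilon$ in $\ell_\infty$, and in $\ell_p$ for all $p\ge p_0(\varepsilon)$. The previous best factor was $3/2-\varepsilon$, and the constant 2 is optimal unless the polynomial hierarchy collapses. We also prove $\Pi_2$-hardness within a constant factor in the Euclidean norm, and in every $\ell_p$ norm.

## 1. Introduction

The covering radius of a lattice $L\subset\mathbb Q^m$ is
$$\mu_p(L)=\max_{t\in\operatorname{span}L}\ \min_{x\in t+L}\|x\|_p .$$
In $\gamma$-GapCRP$_p$, one is given a basis and a rational $r$, and must distinguish $\mu_p(L)\le r$ from $\mu_p(L)>\gamma r$. Throughout, $p\ge 1$ is a fixed rational number or $\infty$, and reductions are deterministic and many-one.

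### Previous results

- Guruswami, Micciancio and Regev [GMR] showed that 2-GapCRP$_p$ is in AM for every $p$. It is therefore not $\Pi_2$-hard unless the polynomial hierarchy collapses.
- Haviv and Regev [HR] proved $\Pi_2$-hardness within $3/2-\varepsilon$ for $p=\infty$, and within some constant for all sufficiently large $p$. The range between $3/2$ and $2$ has been open since 2006.
- Bennett and Ly [BL] proved NP-hardness within a constant below $9/8$ for $p>35.31\ldots$. They ask for which $\gamma$ and $p$ the problem is NP-hard or $\Pi_2$-hard, and single out $p=2$ as the most important case.
- Vallentin [Va] recently proved that the *exact* Euclidean problem is $\Pi_2$-complete. His reduction gives an inverse-polynomial gap.

To our knowledge, no constant-factor hardness was known for any $p\le35$.

### New results

**Theorem 1.** For every $\varepsilon\in(0,1)$ there is $p_0<\infty$ such that $(2-\varepsilon)$-GapCRP$_p$ is $\Pi_2$-hard for all $p_0\le p\le\infty$.

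**Theorem 2.** There is an absolute constant $\gamma_0>1$ such that for every $1\le p<\infty$, and in particular for $p=2$:

(a) $\gamma_0$-GapCRP$_p$ is $\Pi_2$-hard;

(b) $1.01$-GapCRP$_p$ is NP-hard.

For $p>1$, both statements hold for full-rank lattices.

Together with [GMR], Theorem 1 determines the threshold for $\Pi_2$-hardness in $\ell_\infty$. Its lattices, like those of [BL] and unlike those of [HR], are not of full rank.

We do not determine the best constant in Theorem 2. For $p=2$, however, a constant is the most one can expect. Dadush [Da] showed that the slicing conjecture, since proved by Klartag and Lehec [KL], puts $C$-GapCRP$_2$ in coNP for some constant $C$.

### Method

The difficulty in such reductions is that a YES instance must handle *every* target $t$. We start from the way Bai, Bérczi and Nalam [BBN, §3.3] deal with this for the covering radius of cutset codes. They attach constant-size gadgets whose states obey cost bounds at every target, while one target makes all these bounds tight at once. This removes the maximum over targets and leaves a combinatorial minimization over states.

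We build lattice gadgets with these two properties, and companion gadgets with several worst targets to encode universal variables. Near the factor 2, a short vector can mix many states. Our main lemma (Lemma 7) shows that it must still put weight almost 1 on a list of states whose size does not depend on the number of states.

For Theorem 2(a), the gadgets are the lattices $\mathbb Z$ and $D_4$ used by Vallentin. The new ingredient is a perturbation bound whose relative error does not depend on the dimension.

### Results used

**(T1) List decoding [GS].** For every $\alpha>0$ there are $q$ and polynomial-time encodings $\{0,1\}^n\to[q]^N$ with the following property. Given a word, one can list in polynomial time all messages whose encodings agree with it in at least $\alpha N$ positions.

**(T2) PCPs of proximity [BGHSV, DR].** For every NP language of pairs $(\Phi,w)$ and every $\beta>0$, there is a polynomial-time nonadaptive verifier that reads $\Phi$, uses logarithmically many random bits, and queries $O(1)$ bits of $w$ and of a proof. For pairs in the language, some proof is always accepted. If $w$ is $\beta$-far from every $w'$ with $(\Phi,w')$ in the language, every proof is accepted with probability at most $1/2$.

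**(T3) Parallel repetition [Ra].** If a two-prover game has value at most $1-\xi$, where $\xi>0$, then its $T$-fold repetition has value at most $\theta^T$. Here $\theta<1$ depends only on $\xi$ and the number of possible answers.

**(T4) Gap $\forall\exists$-3SAT (Ko and Lin; see [HRT]).** For some rational $\eta\in(0,1)$, it is $\Pi_2$-hard to distinguish true $\forall\exists$ 3-CNF formulas from those in which some universal assignment forces at least an $\eta$ fraction of the clauses to fail.

**(T5) [BGGLT, Theorem 3.1], building on [BRS].** Use expectation norms on $\mathbb R^n$. Given a symmetric rational matrix $A$, it is NP-hard to distinguish the case that $Aw=w$ for some $w\in\{\pm1\}^n$ from the case $\|A\|_{2\to1}\le0.8$. (Any constant above $\sqrt{2/\pi}$ may replace $0.8$.)

## 2. Gadgets for Theorem 1

Fix a prime $P>14$ and put
$$\delta=1/P,\qquad \rho=2-14\delta,\qquad \ell=P^P .$$
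A *body* is a full-dimensional, origin-symmetric rational polytope. A *weighting* is a nonnegative measure of total mass at most $\rho$ on a finite set. Sums of sets are Minkowski sums. All lattices in this section are rational and of full rank.

### 2.1 A switch

The first gadget has a distinguished coordinate $s$. It can be made small after almost every shift of any target, but it is forced to be large at one special target.

**Lemma 3.** Let $G$ be a finite vector space over $\mathbb F_P$. There are a lattice $\Lambda\subset\mathbb R^d\times\mathbb R$, with points written $(u,s)$, and a homomorphism $\iota:G\to\frac1P\Lambda/\Lambda$ such that:

1. Every coset of $\Lambda$ has a point with $\|u\|_\infty\le1$ and $|s|\le1$.
2. For every $t$, all but at most $\ell$ elements $g\in G$ are *quiet for $t$*, meaning that the coset $t+\iota(g)$ has a point with $\|u\|_\infty\le1+\delta$ and $|s|\le\delta$.
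3. For $t^*=(0,1)$, every point of $t^*+\Lambda$ with $\|u\|_\infty<2$ has $|s|\ge1$.

*Proof.* Index the coordinates of $u$ by pairs $(\chi,j)$, where $\chi:G\to\mathbb F_P$ is linear and $j\in[P]$. Let
$$\Lambda=\Big\{\big(2z,\ 2\delta\textstyle\sum_i z_i+2m\big):z\in\mathbb Z^d,\ m\in\mathbb Z\Big\}.$$
Properties 1 and 3 are immediate.

The map $\frac1P\Lambda/\Lambda\to\mathbb F_P^d$ sending $\frac1P(2z,\cdot)$ to $z\bmod P$ is linear and onto. Hence $g\mapsto(\chi(g))_{\chi,j}$ lifts to a homomorphism $\iota$. Adding $\iota(g)$ shifts coordinate $(\chi,j)$ by $2\chi(g)/P$ modulo 2.

Fix $t$ and $j$. For each $\chi$, choose $a_\chi\in\mathbb F_P$ such that $t_{\chi,j}+2a_\chi/P$ is within $\delta$ of an odd integer. Consider the set of $g$ with $\chi(g)\ne a_\chi$ for all $\chi$. It cannot contain $P$ linearly independent vectors, since some $\chi$ would map them onto $\mathbb F_P$. So it has at most $P^{P-1}$ elements.

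Taking the union over $j$, we see that for all but $\ell$ elements $g$, at least $P$ of the $u$-coordinates of $t+\iota(g)$ are within $\delta$ of odd integers. Each such coordinate has two representatives in $[-1-\delta,1+\delta]$, and passing from the lower to the upper one adds $2\delta$ to $s$. We may also add any even integer to $s$. Thus $s$ can take every value in some coset of $2\delta\mathbb Z$, which proves property 2. ∎

### 2.2 Arrays of switches

For a finite set $I$ and a subgroup $C\le G^I$, define the lattice
$$\Lambda(C)=\{(x_i)_{i\in I}:\text{ for some }g\in C,\ x_i\in\iota(g_i)\text{ for all }i\}.$$
Write $x_i=(u_i,s_i)$. For $A\subseteq I$, let $\operatorname{Box}(A)$ be the body given by
$$\|u_i\|_\infty\le1+\delta\ \ (i\in I),\qquad |s_i|\le1\ \ (i\in A),\qquad |s_i|\le\delta\ \ (i\notin A).$$
By Lemma 3, for every target $t$ and every $g\in C$,
$$t+\Lambda(C)\ \text{ meets }\ \operatorname{Box}\big(\{i:g_i\text{ is not quiet for }t_i\}\big).\tag{1}$$

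For $f\in G^I$, choose a target $t^f$ with $t^f_i\in t^*-\iota(f_i)$. For each $x\in t^f+\Lambda(C)$, there is $g\in C$ with $x_i\in t^*+\iota(g_i-f_i)$ for all $i$. Fix one such $g$ and put $Z(x)=\{i:g_i=f_i\}$.

**Lemma 4.** Let $x\in t^f+\Lambda(C)$ with $Z=Z(x)\neq\emptyset$. Let $(K_y)$ be a finite family of bodies, each the convex hull of some boxes, and let $Y$ be a set of indices. Suppose that for $y\notin Y$, every $\operatorname{Box}(A)$ used in $K_y$ has $|A\cap Z|\le2\delta|Z|$. Then every weighting $\nu$ with $x\in\sum_y\nu(y)K_y$ satisfies $\nu(Y)\ge1-6\delta$.

*Proof.* We have $\|u_i\|_\infty\le\rho(1+\delta)<2$, so $|s_i|\ge1$ for $i\in Z$. The seminorm $|Z|^{-1}\sum_{i\in Z}|s_i|$ is at most 1 on every $K_y$, and at most $3\delta$ on $K_y$ for $y\notin Y$. Hence $1\le\nu(Y)+3\delta\rho$. ∎

### 2.3 The universal gadget

Put $b=2\ell P$. Given $q$, let $\mathcal B$ be the family of subsets of $[q]$ of size at most $b$.

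**Lemma 5.** For every $q$ there are a lattice $L_U$, bodies $U_B$ for $B\in\mathcal B$, and targets $t_1,\dots,t_q$ such that:

(a) every coset of $L_U$ meets some $U_B$;

(b) if $x\in t_a+L_U$ and $x\in\sum_B\nu(B)U_B$ for a weighting $\nu$, then $\nu\{B:a\in B\}\ge1-6\delta$.

*Proof.* Take $|G|\ge b^2$ and $I=G^q$. Let $C$ consist of the constant vectors, and put $L_U=\Lambda(C)$. Write $Z_{a,g}=\{i\in I:i_a=g\}$. Call $A\subseteq I$ *small* if $|A|\le\ell|I|/|G|$, and define
$$\operatorname{List}(A)=\{a\in[q]:|A\cap Z_{a,g}|>\delta|Z_{a,g}|\text{ for some }g\}.$$

We claim that $|\operatorname{List}(A)|<b$ when $A$ is small. Otherwise choose $b$ witnessing sets $Z_{a,g}$ with distinct values of $a$. For uniform $i\in I$, these are independent events of probability $1/|G|$. Let $X$ count how many occur. Since $X\le1+\binom X2$,
$$\frac{2\ell}{|G|}=\frac{b\delta}{|G|}<\mathbb E[X\mathbf 1_A]\le\frac{\ell}{|G|}+\frac{b^2}{2|G|^2}\le\frac{\ell+1/2}{|G|},$$
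a contradiction.

Let $U_B$ be the convex hull of the boxes $\operatorname{Box}(A)$ with $A$ small and $\operatorname{List}(A)\subseteq B$. The set $A=\emptyset$ always qualifies. By averaging over $C$, some $g\in C$ makes the set in (1) small. This proves (a).

For (b), let $t_a=t^f$ with $f_i=i_a$. Then $Z(x)=Z_{a,g}$ for some $g$, and Lemma 4 applies with $Y=\{B:a\in B\}$. ∎

### 2.4 The existential gadget

Put $\Delta=\ell P$, $D=6\Delta$ and $c=DP$.

As in [HR], the shifts will come from colouring the vertices of a graph by group elements. Colouring $n$ vertices with $n/P$ colours creates many monochromatic pairs. The next lemma shows that almost all conflicts can nevertheless be confined to the parts of a given partition. Its proof adapts Alon's argument for locally sparse graphs [Al].

**Lemma 6.** Let $k$ be a sufficiently large power of $P$, let $n=k^D$, and let $|G|=n/P$. Partition $[n]$ into $k$ parts. For each pair $u<v$ in different parts, let $F_{uv}\subseteq G$ have size at most $\ell$. Then some $\phi:[n]\to G$ has $\phi(u)-\phi(v)\in F_{uv}$ for at most $\delta n/2$ of these pairs.

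*Proof.* Define a graph $H$ on $[n]\times G$. Each set $\{v\}\times G$ is a clique. For $u<v$ in different parts, join $(u,g)$ to $(v,g')$ when $g-g'\in F_{uv}$. The independent sets of $H$ are the partial colourings without conflicts.

Fix $v$, and obtain $H'$ from $H$ by deleting $\{v\}\times G$. Let $N_g$ be the set of neighbours of $(v,g)$ in $H'$. Choose a uniform independent set $J$ of $H'$ and, independently, a uniform $g\in G$. Each vertex of $H'$ lies in at most $\ell$ of the sets $N_g$, and $|J|\le n$. Therefore
$$\mathbb E|J\cap N_g|\le\ell n/|G|=\Delta.$$

Condition on $g$ and $J\setminus N_g$. Let $X$ be the set of vertices of $N_g$ with no neighbour in $J\setminus N_g$. Then $J\cap N_g$ is uniform among the independent subsets of $X$. Let $M$ be their number.

With probability at least $1/2$, their mean size is at most $2\Delta$. In that case at least half of them have size at most $4\Delta$, so $M\le2(1+|X|)^{4\Delta}$.

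On the other hand, $X$ has at most $\ell$ vertices in each clique $\{u\}\times G$. Colouring these by the part of $u$ and their rank in the clique gives a proper colouring of $X$ with $k\ell$ colours. Thus $M\ge2^{|X|/(k\ell)}$.

So with probability at least $1/2$ we have $M\le2(1+k\ell\log_2M)^{4\Delta}$. For large $k$ this forces $M\le k^{5\Delta}$. Hence
$$\Pr[J\cap N_g=\emptyset]\ge\tfrac12k^{-5\Delta}.$$

The number of independent sets of $H$ that colour $v$ is $|G|\Pr[J\cap N_g=\emptyset]$ times the number that do not. A uniform independent set of $H$ therefore leaves $v$ uncoloured with probability at most $2k^{5\Delta}/|G|\le2P/k$.

Consequently, some independent set leaves at most $2Pn/k$ vertices uncoloured. Colour those uniformly and independently. The expected number of conflicts is at most $(2Pn/k)\Delta$, which is at most $\delta n/2$ for large $k$. ∎

**Lemma 7.** For every finite nonempty set $\Sigma$ there are a lattice $L_E$, bodies $E_y$ for $y\in\Sigma$, and a target $t_E$ such that:

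(a) every coset of $L_E$ meets every $E_y$;

(b) each $x\in t_E+L_E$ has a nonempty list $Y(x)\subseteq\Sigma$ of size at most $c$ such that every weighting $\nu$ with $x\in\sum_y\nu(y)E_y$ satisfies $\nu(Y(x))\ge1-6\delta$.

It is essential that $c$ does not depend on $\Sigma$, and that $Y(x)$ does not depend on $\nu$.

*Proof.* Take $k\ge|\Sigma|$, $n$ and $G$ as in Lemma 6, and regard $\Sigma$ as a subset of $\mathbb F_k$. Identify $[n]$ with the polynomials of degree less than $D$ over $\mathbb F_k$. Let $I$ be the set of pairs $u<v$, and put
$$C=\{(\phi(u)-\phi(v))_{u<v}:\phi\in G^n\},\qquad L_E=\Lambda(C).$$
Say that a pair *agrees at $y$* if $u(y)=v(y)$. Each pair agrees at fewer than $D$ points. Let $E_y$ be the convex hull of the boxes $\operatorname{Box}(A)$ in which all but at most $\delta n/2$ pairs of $A$ agree at $y$.

For (a), fix a target $t$ and partition the polynomials by their value at $y$. Let $F_{uv}$ consist of the elements that are not quiet for $t_{uv}$. Apply Lemma 6 and then (1).

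For (b), take $t_E=t^f$ with $f=0$. Then $Z=Z(x)$ is the set of monochromatic pairs of a colouring, so $|Z|\ge n-|G|\ge n/2$. Let $Y(x)$ consist of those $y$ at which more than $\delta|Z|$ pairs of $Z$ agree. There are at most $D/\delta=c$ of them. If there are none, take any singleton instead.

For $y\notin Y(x)$, every box used in $E_y$ has $|A\cap Z|\le\delta|Z|+\delta n/2\le2\delta|Z|$. Apply Lemma 4. ∎

## 3. Proof of Theorem 1

We reduce from deciding a quantified Boolean formula $\Phi=\forall s\,\exists w\ \psi(s,w)$. All constants in this section depend only on $P$.

### 3.1 A constraint system

Take the encoding $\operatorname{Enc}$ from (T1) with $\alpha=1/(4bc)$. This fixes $q$ and $\mathcal B$.

A word $(B_1,\dots,B_N)\in\mathcal B^N$ *suggests* $s$ if $\operatorname{Enc}(s)_j\in B_j$ for at least $N/(4c)$ positions $j$. All suggested $s$ can be found in polynomial time: for each $i\le b$, decode the word formed by the $i$-th elements of the sets $B_j$, filling missing entries arbitrarily.

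Call a word *good* if $\psi(s,\cdot)$ is satisfiable for every $s$ that it suggests. This is an NP property of $\Phi$ and the word. Encode the symbols in binary and apply (T2). We choose $\beta$ so that a word differing from every good word in more than $N/(4c)$ positions is accepted with probability at most $1/2$.

Introduce variables with values in $\mathcal B$, one for each position $j\in[N]$ and one for each proof bit. Proof bits are read through a fixed surjection $\mathcal B\to\{0,1\}$.

For every random string $\omega$ and every $j\in[N]$, introduce a constraint $(\omega,j)$ stating that the verifier accepts on $\omega$. Its scope consists of the queried variables and the variable $j$. Pad all scopes with dummy variables to a common constant size $a$.

Every good word extends to an assignment satisfying all constraints. The word $(\emptyset,\dots,\emptyset)$ is always good, so the system is always satisfiable. If $\Phi$ is true, every word is good.

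### 3.2 A game for the analysis

Suppose that $\Phi$ is false. Fix $s$ with $\psi(s,\cdot)$ unsatisfiable, and put $\sigma=\operatorname{Enc}(s)$. Call a $c$-tuple of assignments *valid* for the constraint $(\omega,j)$ if all of them satisfy it and at least one assigns to $j$ a set containing $\sigma_j$.

Every $c$-tuple of global assignments is invalid for at least half of the constraints. This is clear if one member violates at least half of them. Otherwise, the word of each member is within $N/(4c)$ positions of a good word, and good words do not suggest $s$. Each member then contains $\sigma_j$ at fewer than $N/(2c)$ positions. Together they miss more than half of the positions.

Consider the following game. Choose a uniform constraint $C$, a uniform variable $v$ in its scope, and a uniform constraint $C'$ whose scope contains $v$. Given $v$, the constraints $C$ and $C'$ are independent and identically distributed. Each prover receives one of them and returns a $c$-tuple of assignments to its scope. The provers win if both tuples are valid and agree, member by member, on all common variables.

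This game has value at most $1-1/(2a)$. Indeed, suppose deterministic strategies lose with probability $\xi$. For each $v$, pick a random constraint $C'_v$ containing it, and give $v$ the $c$ values in the second prover's answer to $C'_v$. If the resulting global tuple is invalid for $C$, the provers lose on $(C,C'_v)$ for some $v$ in the scope of $C$. Hence $1/2\le a\xi$.

Put $r=(2cP)^c+1$. By (T3), we can fix a constant $T$, independent of $\Phi$ and $s$, such that
$$\text{the $T$-fold repeated game has value less than }r^{-2}c^{-2c}.\tag{2}$$

### 3.3 The lattice

The construction uses only the distribution of the provers' questions, which does not depend on $s$.

A *question* $\mathbf C$ is a $T$-tuple of constraints. Let $V(\mathbf C)$ be the union of their scopes. Let $L$ be the direct sum of:

- one copy of $L_U$ for each $j\in[N]$;
- one copy of $L_E$, with $\Sigma=\mathcal B^{V(\mathbf C)}$, for each question $\mathbf C$.

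A random *star* $S=(\mathbf C^1,\dots,\mathbf C^r)$ is sampled as follows. Choose $v_1,\dots,v_T$ independently, each distributed as $v$ in the game. Then choose each constraint $\mathbf C^h_i$ independently and uniformly among those containing $v_i$. Any two entries of a star are distributed as the questions of the repeated game. Testing many questions so that some two must agree follows Feige [Fe]; see also [BK].

Let $V(S)=\bigcup_hV(\mathbf C^h)$. Let $\operatorname{Sat}(S)$ be the nonempty set of assignments to $V(S)$ that satisfy all constraints in $S$. Define the body
$$K_S=\operatorname{conv}\bigcup_{y\in\operatorname{Sat}(S)}\Big(\prod_{j\in V(S)\cap[N]}U_{y_j}\ \times\prod_{\mathbf C\in S}E_{y|V(\mathbf C)}\Big),$$
where the second product is over distinct questions. Write $x_S$ for the projection of a vector $x$ to the summands occurring here.

**Lemma 8.** If $\Phi$ is true, every coset of $L$ contains an $x$ with $x_S\in K_S$ for all stars $S$.

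*Proof.* By Lemma 5(a), choose in each summand $j$ a representative lying in some $U_{B_j}$. The word $(B_j)$ is good, so it extends to a satisfying assignment $y$. By Lemma 7(a), choose in each summand $\mathbf C$ a representative in $E_{y|V(\mathbf C)}$. ∎

**Lemma 9.** If $\Phi$ is false, there is a target $t$ such that every $x\in t+L$ has $\Pr_S[x_S\in\rho K_S]<1/2$.

*Proof.* Take the target $t_{\sigma_j}$ in summand $j$, and $t_E$ in each summand $\mathbf C$. Fix $x\in t+L$. Lemma 7(b) gives a list $Y_{\mathbf C}$ of at most $c$ assignments for each question.

Suppose that $x_S\in\rho K_S$. Then a single weighting $\nu$ on $\operatorname{Sat}(S)$ satisfies
$$x_j\in\sum_y\nu(y)U_{y_j},\qquad x_{\mathbf C}\in\sum_y\nu(y)E_{y|V(\mathbf C)}$$
for all summands of $S$.

Fix $h\in[r]$. Let $H_h$ consist of the members $\alpha\in Y_{\mathbf C^h}$ with $\nu\{y:y|V(\mathbf C^h)=\alpha\}\ge\delta/c$. Each of them satisfies all constraints of $\mathbf C^h$. By Lemma 7(b),
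$$\nu\{y:y|V(\mathbf C^h)\in H_h\}\ge1-7\delta.$$
For each $j\in V(\mathbf C^h)\cap[N]$, Lemma 5(b) gives
$$\nu\{y:\sigma_j\in y_j\}\ge1-6\delta.$$
These two bounds sum to more than $\rho$, so the two sets intersect. Thus some member of $H_h$ assigns to $j$ a set containing $\sigma_j$.

List all of $H_h$ as a $c$-tuple $\tau_h$, with repetitions if necessary. Then $\tau_h$ is valid for every constraint of $\mathbf C^h$.

Under the product measure $\nu^{\otimes c}$, the tuples in $\operatorname{Sat}(S)^c$ that restrict to $\tau_h$ have mass at least $(\delta/c)^c$. The total mass is less than $2^c<r(\delta/c)^c$. So two of these $r$ sets of tuples intersect. For the corresponding $h<h'$, the tuples $\tau_h$ and $\tau_{h'}$ agree on common variables, and hence are winning answers in the repeated game.

Now suppose that $x_S\in\rho K_S$ with probability at least $1/2$. Then for some fixed $h<h'$, with probability at least $r^{-2}$, the set $Y_{\mathbf C^h}^c\times Y_{\mathbf C^{h'}}^c$ contains a winning pair. Let each prover answer $\mathbf C$ with a uniform element of $Y_{\mathbf C}^c$. They win with probability at least $r^{-2}c^{-2c}$, contradicting (2). ∎

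### 3.4 Passing to $\ell_p$

Let $\mathcal S$ be the set of stars of positive probability. It has polynomial size. Up to renaming coordinates, there are only constantly many bodies $K_S$. Each is therefore defined by at most a constant number $F$ of rational inequalities $|\lambda(x_S)|\le1$, with coefficients of constant size.

Form a matrix $A$ whose rows are these functionals, repeating those of $S$ exactly $\lceil|\mathcal S|\Pr[S]\rceil$ times. It has $R\le2F|\mathcal S|$ rows. It is injective, because every summand occurs in some star and every $K_S$ is bounded. The reduction outputs the lattice $AL$.

If $\Phi$ is true, Lemma 8 gives $\mu_p(AL)\le R^{1/p}$.

If $\Phi$ is false, Lemma 9 gives a coset in which every vector has at least $|\mathcal S|/2\ge R/(4F)$ entries of absolute value greater than $\rho$. Hence
$$\mu_p(AL)>\rho\,(4F)^{-1/p}R^{1/p}.$$

Both bounds include $p=\infty$. Choose $P$ with $14/P<\varepsilon/2$, and then $p_0$ with $\rho(4F)^{-1/p_0}>2-\varepsilon$. A sufficiently close rational upper bound on $R^{1/p}$ serves as the radius. ∎

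## 4. Proof of Theorem 2

Notation in this section is independent of Sections 2 and 3, and $|\cdot|$ is Euclidean length. For a full-rank lattice $L$ and a positive definite quadratic form $Q$, put
$$\mu_Q(L)^2=\max_t\min_{x\in t+L}Q(x).$$
We prove both gaps for $\mu_Q$ and then transfer them to $\ell_p$.

### 4.1 A dimension-free perturbation lemma

Let $L=\bigoplus_i\Lambda_i$, where each block is $2\mathbb Z$ or $D_4=\{z\in\mathbb Z^4:\sum z_j\text{ is even}\}$.

The block $2\mathbb Z$ has one *hole*, the set $\{\pm1\}$. The block $D_4$ has three holes: $S_0=\{\pm e_1,\dots,\pm e_4\}$, and the sets $S_+$ and $S_-$ of vectors in $\{\pm\frac12\}^4$ with an even and an odd number of minus signs. We use these standard facts (see [Va, §3]):

- Each hole is symmetric under negation, and is the set of unit vectors in one coset of its block. All other vectors of that coset have squared length at least 3.
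- The Voronoi cell of a block is the convex hull of its holes. Distinct vertices are at distance at least 1.

Let $F(x)=\sum_e b_e(x_{i(e)},x_{j(e)})$, where each $b_e$ is bilinear and $|b_e(u,v)|\le|u||v|$. Let $d_i\ge1$ be the number of times block $i$ occurs as an argument, and put $W=\sum_i d_i$. Define
$$\operatorname{val}(F)=\max_{\text{holes }(S_i)}\ \min_{z\in\prod_i S_i}F(z),\qquad Q(x)=\sum_id_i|x_i|^2+\varepsilon F(x).$$

**Lemma 10.** For $0<\varepsilon\le1/6$, the form $Q$ is positive definite and
$$0\le\mu_Q(L)^2-W-\varepsilon\operatorname{val}(F)\le80\varepsilon^2W.$$

Vallentin's estimate [Va, §3.2] requires $\varepsilon=O(1/\dim L)$. We use his averaging over $\pm z$ and a form of his inequality (4) below. To allow constant $\varepsilon$, we decide separately in each block whether to follow $z$.

*Proof.* Positive definiteness follows from $|F(x)|\le\frac12\sum_i d_i|x_i|^2$. If all $|z_i|=1$ and $h=x-z$, bilinearity gives
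$$|F(x)-F(z)|\le\sum_id_i\big(|h_i|+\tfrac12|h_i|^2\big).\tag{3}$$

*Lower bound.* Take holes $S_i$ attaining $\operatorname{val}(F)$, and let $x$ be any vector in the corresponding coset of $L$. Put $z_i=x_i$ if $x_i\in S_i$. Otherwise choose any $z_i\in S_i$. In the latter case $|x_i|^2\ge3$ and $|h_i|\le 2|x_i|$, so
$$|h_i|+\tfrac12|h_i|^2\le4|x_i|^2\le6(|x_i|^2-1).$$
By (3), $Q(x)\ge W+\varepsilon F(z)\ge W+\varepsilon\operatorname{val}(F)$.

*Upper bound.* Let $t$ be any target, reduced so that each $t_i$ lies in its Voronoi cell. Let $v_i$ be a vertex nearest to $t_i$, let $S_i$ be the hole containing it, and put $r_i=t_i-v_i$. Writing $t_i=\sum_v\beta_vv$ as a convex combination of vertices, we get
$$1-|t_i|^2=\tfrac12\sum_{v,v'}\beta_v\beta_{v'}|v-v'|^2\ge\tfrac12\sum_{v,v'}\beta_v\beta_{v'}|v-v'|\ge\tfrac12\sum_v\beta_v|v-t_i|\ge\tfrac12|r_i|.\tag{4}$$

Choose $z\in\prod_i S_i$ with $F(z)\le\operatorname{val}(F)$, and a single uniform sign $\sigma$. Define $x\in t+L$ by
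$$x_i=\begin{cases}\sigma z_i+r_i&\text{if }|r_i|\le8\varepsilon,\\ t_i&\text{otherwise.}\end{cases}$$
Put $h=x-\sigma z$. Then $|h_i|\le2$ and $F(\sigma z)=F(z)$, so (3) gives
$$Q(x)\le\varepsilon\operatorname{val}(F)+\sum_id_i\big(|x_i|^2+2\varepsilon|h_i|\big).$$
In the first case, the bracket has expectation $1+|r_i|^2+2\varepsilon|r_i|\le1+80\varepsilon^2$. In the second case, (4) bounds it by $1-4\varepsilon+4\varepsilon=1$. One of the two signs therefore gives the required bound. ∎

### 4.2 The $\Pi_2$-hard gap

Take a formula from (T4) with $m$ clauses of three literals each, repetitions allowed, and no unused variables. Let $m'\le3m$ be the number of occurrences of universal variables.

Use blocks $2\mathbb Z$ for a reference coordinate $z_0$, a coordinate $z_v$ for each variable, and a coordinate $w_C$ for each clause. Use a block $D_4$, with vector $y_v$, for each universal variable. Represent the literals $v$ and $\neg v$ by $z_v$ and $-z_v$. A literal is true when its value differs from $z_0$.

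Put $N(u,v,w)=uv+vw+wu$. On signs, this is $3$ if all three are equal and $-1$ otherwise. For each clause $C$ with literals $l_1,l_2,l_3$, take the term
$$N(l_1,l_2,w_C)+N(-w_C,l_3,z_0).$$
Its minimum over $w_C=\pm1$ is $-2$ if $C$ is satisfied, and $2$ otherwise.

Put $a=(1,1,1,0)$ and $a'=\frac12(3,1,1,1)$. For each occurrence of a universal variable $v$, take the term
$$-4z_0\langle y_v,a+a'\rangle-4z_v\langle y_v,a-a'\rangle.$$
It equals $-8z_0\langle y_v,a\rangle$ if $v$ is false, and $-8z_0\langle y_v,a'\rangle$ if $v$ is true. Its minimum over $y_v$ in each hole is:

| | $S_0$ | $S_+$ | $S_-$ |
|---|---|---|---|
| $v$ false | $-8$ | $-12$ | $-12$ |
| $v$ true | $-12$ | $-12$ | $-8$ |

Thus $S_0$ prescribes "true" and $S_-$ prescribes "false", with a penalty of 4 per occurrence for deviating. The hole $S_+$ prescribes nothing.

Let $F$ be the sum of all these terms, divided by 14. Since $4|a+a'|=4\sqrt{11}<14$ and $4|a-a'|=4$, Lemma 10 applies, with $W=2(6m+2m')\le24m$. Put $F_0=-(2m+12m')/14$.

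If the formula is true, then $\operatorname{val}(F)=F_0$.

In the NO case, choose holes prescribing the bad universal assignment. An assignment that deviates from it on variables with $k$ occurrences in total pays $4k$, and still violates at least $\eta m-k$ clauses. Therefore
$$\operatorname{val}(F)\ge F_0+4\eta m/14\ge F_0+\eta W/84.$$

Take $\varepsilon=\eta/13440$, so that $80\varepsilon=\eta/168$. Put $R_0=W+\varepsilon F_0+80\varepsilon^2W$, which lies in $(0,2W]$. Lemma 10 gives $\mu_Q^2\le R_0$ in the YES case, and
$$\mu_Q^2\ge R_0+\varepsilon\eta W/168\ge(1+\varepsilon\eta/336)R_0$$
in the NO case. This is a constant gap.

### 4.3 The explicit NP-hard gap

In this subsection, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ are the expectation 2-norm and inner product. Given $A$ from (T5), let $P$ be the orthogonal projection onto $\ker(A-I)$. Take
$$L=2\mathbb Z^n,\qquad Q(x)=\|x\|^2-\tfrac18\|Px\|^2.$$

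Suppose that $Aw=w$ with $w\in\{\pm1\}^n$. For every real $\theta$,
$$Q(x)\le\|x\|^2-\tfrac18\langle x,w\rangle^2\le\|x-\theta w\|^2+7\theta^2.$$
For any real $u$, the distances of $u+\frac19$ and $u-\frac19$ to $2\mathbb Z$ are each at most 1, and their sum is at most $\frac{16}9$. Their squares thus average at most $\frac12(1+\frac{49}{81})=\frac{65}{81}$. For any target, round coordinatewise and average over $\theta=\pm\frac19$. This gives
$$\mu_Q^2\le\tfrac{65}{81}+\tfrac7{81}=\tfrac89 .$$

Suppose instead that $\|A\|_{2\to1}\le0.8$. Symmetry gives $P=PA$, and duality gives $\|Pz\|\le\|Az\|\le0.8$ for all sign vectors $z$. Write a vector with odd integer entries as $x=z+h$, where $z=\operatorname{sign}x$. Then $\langle z,h\rangle\ge0$, so
$$Q(x)\ge1+\|h\|^2-\tfrac18(0.8+\|h\|)^2\ge1-\tfrac{0.64}7 .$$
Hence $\mu_Q^2\ge1-0.64/7>1.011^2\cdot\frac89$.

### 4.4 Transfer to $\ell_p$

The use of norm embeddings for lattice problems is due to Regev and Rosen [RR]. We need a deterministic version.

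**Lemma 11.** Fix $1\le p<\infty$ and $\zeta>0$. From rational $L$ and $Q$, one can compute in polynomial time a rational lattice $L'$ with
$$(1-\zeta)\mu_Q(L)\le\mu_p(L')\le(1+\zeta)\mu_Q(L).$$
For $p>1$, the lattice $L'$ can be taken of full rank.

*Proof.* Each step below incurs an arbitrarily small constant relative error. First diagonalize $Q$ over $\mathbb Q$ and approximate the square roots of the diagonal entries. This reduces to $Q(x)=|x|^2$ on $\mathbb R^n$.

For a constant $k$, take an explicit uniform sample space of polynomial size for $k$-wise independent signs $(\xi_{ij})_{i\le n,\,j\le k}$ [ABI]. For a unit vector $x$, put $X=k^{-1/2}\sum_{i,j}x_i\xi_{ij}$. Its first $k$ moments are those of a sum of independent signs with variance 1 and coefficients of size at most $k^{-1/2}$.

Along any sequence with $k\to\infty$, however $n$ and $x$ vary, every moment of $X$ therefore tends to that of a standard Gaussian $g$. The method of moments and uniform integrability give $\mathbb E|X|^p\to\mathbb E|g|^p$. Since the sequence was arbitrary, the convergence is uniform in $n$ and $x$.

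Fix $k$ large. Let $H_p$ have one row $(\sum_j\xi_{ij})_{i\le n}$ for each sample point. After a rational scaling, $\|H_px\|_p/|x|$ is as close to 1 as desired for all $x\ne0$. Then $L'=H_pL$ has the required covering radius.

For full rank, use $H=H_{p'}$, where $1/p+1/p'=1$. By duality, the quotient norm
$$\min\{\|y\|_p:H^{\mathsf T}y=x\}=\max_{u\ne0}\frac{u^{\mathsf T}x}{\|Hu\|_{p'}}$$
approximates $|x|$. Let $J$ be a rational right inverse of $H^{\mathsf T}$, and let $b_1,b_2,\dots$ be a rational basis of $\ker H^{\mathsf T}$. Put
$$L'=JL+\tau\sum_j\mathbb Zb_j.$$
This lattice has full rank. Its covering radius is at least that of $L$ in the quotient norm, and exceeds it by at most $\tau\sum_j\|b_j\|_p$. A rational $\tau>0$ of polynomial bit length makes this error negligible. ∎

Apply Lemma 11, with $\zeta$ sufficiently small, to the instances of §4.2 and §4.3. Their gaps do not depend on $p$, so both parts of Theorem 2 follow. ∎
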